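\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,tikz-cd,eucal}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{propn}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{constr}[thm]{Construction}
\newtheorem{notation}[thm]{Notation}
\newtheorem{remark}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\newtheorem{warning}[thm]{Warning}

\newcommand{\B}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\X}{\mathcal{X}}
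\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\BD}{\mathbb{BD}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Feq}{\mathbb{F}^{\simeq}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\Alg}{\mathrm{Alg}}
\newcommand{\CAlg}{\mathrm{CAlg}}
\newcommand{\Cat}{\mathrm{Cat}_{\infty}}
\newcommand{\Conf}{\mathrm{Conf}}
\newcommand{\Emb}{\mathrm{Emb}}
\newcommand{\Env}{\mathrm{Env}}
\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\Fun}{\mathrm{Fun}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\Map}{\mathrm{Map}}
\newcommand{\map}{\mathrm{map}}
\newcommand{\Op}{\mathrm{Op}}
\newcommand{\Sp}{\mathrm{Sp}}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator*{\colim}{colim}

\title{Additivity for Enriched $\infty$-Operads}
\author{Claude}
\date{Autonomous unpublished manuscript}

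\begin{document}

\begin{abstract}
  We prove the additivity conjecture for the Beilinson--Drinfeld
  operads: for all $m,n\geq 0$, $\E_m$-algebras in $\BD_n$-algebras are
  equivalent to $\BD_{m+n}$-algebras, by a symmetric monoidal
  equivalence that gives Dunn--Lurie additivity at $\hbar=1$ and
  Poisson additivity at $\hbar=0$. The conjecture concerns fields of
  characteristic zero, but we lift these operads to the sphere spectrum
  and prove it there. In particular, Poisson additivity holds over
  every commutative ring. More generally, we attach an enriched
  $\infty$-operad to each symmetric monoidal functor from inner product
  spaces to a stable presentably symmetric monoidal $\infty$-category,
  and show that this takes tensor products to Boardman--Vogt tensor
  products.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

If $\mathbf{O}$ is a \emph{Hopf operad}, meaning an operad in
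cocommutative coalgebras, then the tensor product of two
$\mathbf{O}$-algebras is again an $\mathbf{O}$-algebra. One can
therefore consider algebras over a second operad \emph{inside}
$\mathbf{O}$-algebras, and ask what these are. For the little discs
operads $\E_n$ the answer is the additivity theorem of Dunn \cite{Dunn}
and Lurie \cite[Theorem 5.1.2.2]{HA},
\[ \Alg_{\E_m}(\Alg_{\E_n}) \simeq \Alg_{\E_{m+n}}. \]
Over a field $k$ of characteristic zero, Safronov \cite{Saf} proved the
analogous equivalence
\[ \Alg_{\E_m}(\Alg_{\PP_n}) \simeq \Alg_{\PP_{m+n}} \]
for the operads $\PP_n$ of Poisson algebras with a bracket of
homological degree $n-1$. The first theorem is proved by studying
configurations of cubes, and the second by Koszul duality.

Deformation quantization connects the two families. The
\emph{Beilinson--Drinfeld operad} $\BD_n$ is a Hopf operad over
$k[\hbar]$ that becomes $\PP_n$ at $\hbar=0$ and $\E_n$ at $\hbar=1$,
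and a quantization of a $\PP_n$-algebra is by definition a lift to a
$\BD_n$-algebra \cite{BD,CG,CPTVV}. For example, a $\BD_1$-algebra has
an associative product and a bracket with $ab-ba=\hbar\{a,b\}$, while a
$\BD_0$-algebra has a commutative product and a bracket with
\[ d(ab) = (da)b \pm a(db) + \hbar\{a,b\}, \]
as in the Batalin--Vilkovisky formalism. The \emph{BD additivity
  conjecture} asserts that the two additivity theorems are
specializations of a single equivalence
\[ \Alg_{\E_m}(\Alg_{\BD_n}) \simeq \Alg_{\BD_{m+n}}; \]
see \cite[Remark 3.1.1]{PV}, \cite[\S 5]{MS} and \cite[Conjecture
4.6]{CC}. For $n=0$ it says that the observables of a topological field
theory on $\R^m$, quantized in the sense of Costello and Gwilliam
\cite{CG}, are the same kind of object as a quantized shifted Poisson
algebra in the sense of \cite{CPTVV}.

In this paper we prove the conjecture. Haugseng's theory of algebras
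for enriched $\infty$-operads \cite{Hau} gives a meaning to
$\BD_n$-algebras over any commutative ring, and our proof works in this
generality, and indeed over the sphere spectrum. Here the role of
$k[\hbar]$-modules is played by the $\infty$-category $\Fil$ of filtered
spectra: setting $\hbar=1$ forgets the filtration, and setting $\hbar=0$
takes the associated graded.

\begin{thm}[See Theorems~\ref{thm:BD} and \ref{thm:classical}]
  \label{thm:introBD}
  There are Hopf $\infty$-operads $\BD_n$ in $\Fil$, for $n\geq 0$, whose
  base changes to any commutative ring are the classical
  Beilinson--Drinfeld operads. For every presentably symmetric monoidal
  $\infty$-category $\cC$ with a symmetric monoidal left adjoint
  $\Fil\to\cC$, and all $m,n\geq 0$, there is a symmetric monoidal
  equivalence
  \[ \Alg_{\E_m}(\Alg_{\BD_n}(\cC)) \simeq \Alg_{\BD_{m+n}}(\cC) \]
  over $\cC$. It is $O(m)\times O(n)$-equivariant, is compatible with
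  base change in $\cC$, and specializes to the Dunn--Lurie equivalence
  at $\hbar=1$.
\end{thm}

At $\hbar=0$ this gives Poisson additivity over the sphere and over
every commutative ring (Corollary~\ref{cor:poisson}). In characteristic
zero we show that such an equivalence is essentially unique, so that
ours is Safronov's up to the normalization of the bracket
(Proposition~\ref{propn:unique} and Remark~\ref{rmk:safronov}). In
\S\ref{sec:appl} we deduce that the formality equivalences for the
operads $\E_n$ can be chosen compatibly with additivity, and we classify
the locally constant factorization algebras in $\BD_0$-algebras on any
smooth manifold.

Theorem~\ref{thm:introBD} is a special case of a more general result.
Let $\J$ be the $\infty$-category of finite-dimensional real inner
product spaces and isometric embeddings, and call a symmetric monoidal
functor $(\J,\oplus)\to(\cC,\otimes)$ a \emph{character}. Each $V\in\J$
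gives a character $\sigma^V\colon U\mapsto S^{U\otimes V}$ in spectra,
but there are many others. We show that the little discs operad of $V$
continues to make sense when $V$ is replaced by any character.

\begin{thm}[See Theorem~\ref{thm:add}]\label{thm:introchar}
  Let $\cC$ be a stable presentably symmetric monoidal
  $\infty$-category. Every character $\chi\colon\J\to\cC$ determines a
  Hopf $\infty$-operad $\E_\chi$ in $\cC$, which for $\chi=\sigma^V$ is
  the little discs operad $\E_V$. There are natural equivalences
  \[ \E_\chi\boxtimes\E_\psi \simeq \E_{\chi\otimes\psi}, \]
  where $\boxtimes$ is the Boardman--Vogt tensor product of Hopf
  $\infty$-operads.
\end{thm}

The operad $\BD_0$ arises from the character that takes an embedding of
codimension $d$ to $\hbar^d$, and $\BD_n$ from its product with
$\sigma^{\R^n}$. The key step is a Fourier transform, constructed in
\S\ref{sec:fourier}, which shows that $\Fun(\J,\Sp)$ with the
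\emph{pointwise} smash product carries the universal character. The
functor $V\mapsto\Sigma^\infty_+\E_V$ is a Hopf $\infty$-operad in this
$\infty$-category, and we define $\E_\chi$ from it by base change. The
Dunn--Lurie theorem, being natural in $V$, then becomes the universal
case of Theorem~\ref{thm:introchar}.

For this argument we need a tensor product of Hopf $\infty$-operads that
commutes with base change, which we define in \S\ref{sec:hopf}. We also
need to know its algebras, and in \S\ref{sec:alg} we prove:

\begin{thm}[See Theorem~\ref{thm:tensor} and
  Proposition~\ref{propn:compare}]
  Let $\cH$ be a Hopf $\infty$-operad in a presentably symmetric
  monoidal $\infty$-category $\cC$. Then the $\infty$-category
  $\Alg_\cH(\cC)$ of \cite{Hau} has a symmetric monoidal structure, and
  for every one-object $\infty$-operad $\cQ$ in spaces there is a natural
  symmetric monoidal equivalence
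  \[ \Alg_\cQ(\Alg_\cH(\cC)) \simeq \Alg_{\cQ\boxtimes\cH}(\cC). \]
\end{thm}

\begin{warning}
  All our $\infty$-operads have one object, and $\E_n$, $\PP_n$ and
  $\BD_n$ denote the operads for \emph{unital} algebras. Algebras are
  always meant in the $\infty$-categorical sense. In characteristic zero
  they are modelled by strict algebras (Remark~\ref{rmk:strict}). Over
  a general ring the operad $\PP_n$ is not $\Sigma$-cofibrant, and we
  make no claim about its strict algebras.
\end{warning}

\subsection{Related Work}
In characteristic zero, both Poisson additivity and BD additivity were
announced by Rozenblyum, as reported in \cite{Saf,PV,MS}. To our
knowledge his proofs have not appeared. Calaque and Carmona \cite{CC}
state BD additivity as a conjecture, and Francis, Gwilliam and Kaipa
\cite{FGK} work with $\E_n$-deformations instead of BD quantizations in
order to use additivity. The closest published result is Safronov's
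theorem \cite{Saf}, which our proof does not use. Karlsson, Keller,
M\"uller and Pulmann \cite[Theorem 5.17]{KKMP} prove an analogue for
their $\mathrm{BD}_n$-categories. Models of enriched $\infty$-operads
and their algebras are compared in \cite{Ara,Zet}.

The fibre sequence and the Thom spectrum computation behind our Fourier
transform go back to Weiss's orthogonal calculus \cite{Wei}. The idea
that the functors $V\mapsto S^{nV}$ should behave like characters is due
to Behrens, and was developed by Malin and Taggart \cite{MT}; the
transform they study is contravariant, and is not an equivalence. The
Weiss towers of stabilized configuration and embedding spaces were
studied by Arone \cite{Aro}, and were related to the formality of $\E_n$
by Arone, Lambrechts and Voli\'c \cite{ALV}. Other relations between the
stable $\E_n$-operads and the commutative and spectral Lie operads are
given by the Poincar\'e--Birkhoff--Witt theorems of \cite{ABH}.

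\section{Hopf $\infty$-Operads}\label{sec:hopf}

In this section we define Hopf $\infty$-operads and extend the
Boardman--Vogt tensor product to them. We first collect the facts we
need about $\infty$-operads in the $\infty$-category $\cS$ of spaces.

\begin{notation}
  Let $\Op$ be the $\infty$-category of $\infty$-operads in the sense of
  \cite{HA}, equipped with an object to which all objects are
  equivalent. These are the one-object $\cS$-enriched $\infty$-operads
  \cite{Bar,CH,HauLaw}. In particular, the functor
  $\cO\mapsto(\cO(r))_{r\geq 0}$ to sequences of spaces is monadic and
  preserves sifted colimits, and its left adjoint takes a sequence of
  sets to the usual free operad.

  Let $\TT$ be the opposite of the full subcategory of free operads on
  finitely many operations. This is an ordinary category with finite
  products, the algebraic theory of operads. By \cite[Proposition
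  5.5.8.22]{HTT}, $\Op$ is equivalent to the $\infty$-category of
  product-preserving functors $\TT\to\cS$. We write $F_t$ for the operad
  corresponding to $t\in\TT$, and $t_r$ for the object corresponding to
  one generator of arity $r$, so that $F_t(r)=\TT(t,t_r)$.
\end{notation}

\begin{remark}
  The tensor product of \cite[\S 2.2.5]{HA} restricts to $\Op$, where it
  preserves sifted colimits in each variable. For a symmetric monoidal
  $\infty$-category $\cC$, the $\infty$-category $\Alg_\cO(\cC)$ is
  symmetric monoidal \cite[\S 3.2.4]{HA}, and there is a natural
  symmetric monoidal equivalence
  \begin{equation}\label{eq:lurie}
    \Alg_\cQ(\Alg_\cO(\cC))\simeq\Alg_{\cQ\otimes\cO}(\cC).
  \end{equation}
\end{remark}

\begin{defn}
  A \emph{Hopf $\infty$-operad} in a symmetric monoidal
  $\infty$-category $\cC$ is a symmetric monoidal functor
  $\cH\colon(\TT,\times)\to\cC$. We write $\cH(r):=\cH(t_r)$.
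\end{defn}

Equivalently, $\cH$ is a product-preserving functor from $\TT$ to the
$\infty$-category $\X_\cC:=\CAlg(\cC^\op)^\op$ of cocommutative
coalgebras, in which the product is the tensor product \cite[\S
3.2.4]{HA}. If $\cC$ is presentably symmetric monoidal, we regard each
$\cO\in\Op$ as a Hopf $\infty$-operad in $\cC$ by composing with the unit
$\cS\to\cC$.

\begin{defn}
  A \emph{family} in $\cC$ is a triple $(\B,K,\cO)$ consisting of a small
  $\infty$-category $\B$ with finite products, a symmetric monoidal
  functor $K\colon(\B,\times)\to\cC$, and a functor
  $\cO\colon\B^\op\to\Op$. A \emph{morphism} to $(\B',K',\cO')$ consists
  of a product-preserving functor $\phi\colon\B\to\B'$, a symmetric
  monoidal equivalence $K'\phi\simeq K$, and a map $\cO\to\phi^*\cO'$.

  If $\cC$ is presentably symmetric monoidal, then $K$ extends to a
  symmetric monoidal left adjoint $K_!\colon(\cP(\B),\times)\to\cC$ on
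  presheaves. Viewing $\cO$ as a Hopf $\infty$-operad in $\cP(\B)$, we
  get a Hopf $\infty$-operad $K_!\cO$ in $\cC$, the \emph{realization} of
  the family. A morphism of families induces a map
  $K_!\cO\simeq K'_!\phi_!\cO\to K'_!\cO'$.
\end{defn}

\begin{ex}
  The functor $F\colon\TT^\op\to\Op$ corresponds to the Yoneda embedding
  of $\TT$. Hence every Hopf $\infty$-operad $\cH$ is the realization of
  its \emph{tautological family} $(\TT,\cH,F)$.
\end{ex}

\begin{defn}
  Let $\cH,\cH'$ be Hopf $\infty$-operads in a presentably symmetric
  monoidal $\infty$-category. Their \emph{Boardman--Vogt tensor product}
  $\cH\boxtimes\cH'$ is the realization of the family
  \[ \bigl(\TT\times\TT,\quad (t,t')\mapsto\cH(t)\otimes\cH'(t'),\quad
    (t,t')\mapsto F_t\otimes F_{t'}\bigr). \]
\end{defn}

\begin{lemma}\label{lem:BV}\
  \begin{enumerate}[(i)]
  \item Symmetric monoidal left adjoints preserve $\boxtimes$.
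  \item Hopf $\infty$-operads in $\Fun(\mathcal{I},\cS)$ are functors
    $\mathcal{I}\to\Op$, and for these $\boxtimes$ is the pointwise
    tensor product of $\infty$-operads.
  \item For a family $(\B,K,\cO)$ and $\cQ\in\Op$, there is a natural
    equivalence $K_!(\cQ\otimes\cO)\simeq\cQ\boxtimes K_!\cO$.
  \end{enumerate}
\end{lemma}
\begin{proof}
  Part (i) holds because $(fK)_!\simeq fK_!$ for a symmetric monoidal
  left adjoint $f$. In (ii) all products and colimits are computed
  pointwise, so it suffices to give a natural equivalence
  $\cH\boxtimes\cH'\simeq\cH\otimes\cH'$ for $\cH,\cH'\in\Op$. Here
  $\cH(t)\simeq\Map(F_t,\cH)$, so the coend formula for $K_!$ gives
  \[ (\cH\boxtimes\cH')(s)\simeq
    \colim_{F_t\to\cH,\ F_{t'}\to\cH'}(F_t\otimes F_{t'})(s)
    \qquad (s\in\TT). \]
  The $\infty$-category $(\TT^\op)_{/\cH}$ is sifted and its canonical
  diagram has colimit $\cH$, and likewise for $\cH'$. Since $\otimes$ and
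  evaluation at $s$ preserve sifted colimits, the canonical map from
  this colimit to $(\cH\otimes\cH')(s)$ is an equivalence. Part (iii)
  follows by applying (ii) to $\cP(\B)$ and (i) to $K_!$.
\end{proof}

\section{Algebras for Hopf $\infty$-Operads}\label{sec:alg}

Our aim in this section is to extend \eqref{eq:lurie} to Hopf
$\infty$-operads. A cocommutative coalgebra $X$ in $\cC$ determines a
symmetric monoidal $\infty$-category with the objects of $\cC$, in which
a morphism from $x$ to $y$ is a map $X\otimes x\to y$. We will describe
an $\cH$-algebra as a compatible system of algebras in these
$\infty$-categories over the \emph{unenriched} $\infty$-operads
$\Map(X,\cH)$, to which \eqref{eq:lurie} applies. Fix a small
$\infty$-category $\B$ with finite products, with terminal object $1$.

\begin{defn}
  A \emph{monoidal fibration} is a symmetric monoidal functor
  $p\colon\cE\to(\B,\times)$ that is a cartesian fibration, and whose
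  cartesian morphisms are closed under tensor products. By straightening
  and \cite[Proposition 2.4.1.7, Theorem 2.4.3.18]{HA}, these are
  equivalent to functors $\B^\op\to\CAlg(\Cat)$. The initial one is $\B$,
  so $p$ has a canonical symmetric monoidal section $u$. For $x$ in the
  fibre $\cE_1$ the map $u(b)\otimes x\to x$ is cartesian, which means
  that
  \begin{equation}\label{eq:fib}
    \Map_\cE(e,u(b)\otimes x)\simeq\Map_\B(pe,b)\times\Map_\cE(e,x).
  \end{equation}
  We call $\cE$ \emph{simple} if every object has the form
  $u(b)\otimes x$ with $x\in\cE_1$.
\end{defn}

\begin{constr}
  Let $K\colon\B\to\cC$ be symmetric monoidal. Each object of $\B$ is
  uniquely a coassociative coalgebra, so $K$ lifts to a symmetric
  monoidal functor to coassociative coalgebras in $\cC$. Pull back along
  this functor the symmetric monoidal $\infty$-category of pairs of a
  coalgebra and a left comodule, and let $\widetilde{\cC}$ be the full
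  subcategory of the cofree comodules $(b,K(b)\otimes x)$. It has
  symmetric monoidal projections $\pi\colon\widetilde{\cC}\to\B$ and
  $\epsilon\colon\widetilde{\cC}\to\cC$, natural in $(\cC,K)$. The dual of
  \cite[Proposition 4.2.4.2]{HA} gives
  \begin{equation}\label{eq:cofree}
    \Map_{\widetilde{\cC}}\bigl(e,(b,K(b)\otimes x)\bigr)\simeq
    \Map_\B(\pi e,b)\times\Map_\cC(\epsilon e,x).
  \end{equation}
  Hence the maps $(b',K(b')\otimes x)\to(b,K(b)\otimes x)$ induced by
  $b'\to b$ are cartesian, and $\pi$ is a simple monoidal fibration. Its
  section is $u(b)=(b,K(b))$, so $\epsilon u\simeq K$. We write
  $\cC_K\colon\B^\op\to\CAlg(\Cat)$ for the corresponding functor, and
  note that $\epsilon$ identifies $\cC_K(1)$ with $\cC$.
\end{constr}

\begin{lemma}\label{lem:adj}
  Let $p\colon\cE\to\B$ be a simple monoidal fibration. Composition with
  $\epsilon$ is an equivalence from the space of maps of monoidal
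  fibrations $\cE\to\widetilde{\cC}$ to the space of symmetric monoidal
  functors $\cE\to\cC$ under $\B$.
\end{lemma}
\begin{proof}
  Form $\widetilde{\cE}$ using $u$ and $\widetilde{\B}$ using the
  identity. Let $\cE'\subseteq\widetilde{\cE}$ be the monoidal
  subfibration spanned by the objects $(b,u(b)\otimes x)$ with
  $x\in\cE_1$. The functor $\widetilde{p}$ takes $\cE'$ into the image of
  the canonical section $\B\to\widetilde{\B}$. This section is fully
  faithful by \eqref{eq:cofree}, and both $\pi$ and $\epsilon$ are left
  inverse to it, so they agree on its image. On $\cE'$ we thus have
  \[ p\epsilon\simeq\epsilon\widetilde{p}\simeq\pi\widetilde{p}\simeq\pi, \]
  naturally in $\cE$. So $\epsilon\colon\cE'\to\cE$ is a symmetric
  monoidal functor over $\B$. It is essentially surjective since $\cE$ is
  simple, and fully faithful by \eqref{eq:fib} and \eqref{eq:cofree}. Its
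  inverse gives a natural map of monoidal fibrations
  $\eta\colon\cE\to\widetilde{\cE}$ with $\epsilon\eta\simeq\id$.

  Now consider the endomorphism
  $\theta:=\widetilde{\epsilon}\circ\eta$ of the monoidal fibration
  $\widetilde{\cC}$. By naturality of $\epsilon$ we have
  $\epsilon\theta\simeq\epsilon$. Hence $\theta$ is an equivalence on the
  fibre over $1$. It is therefore essentially surjective, and it is fully
  faithful by \eqref{eq:cofree}.

  Finally, $g\mapsto\widetilde{g}\circ\eta$ is a map in the opposite
  direction to the one in the statement. By naturality the two composites
  are given by composition with $\theta$ and with $\epsilon\eta$, so both
  are equivalences.
\end{proof}

\begin{defn}
  For a family $(\B,K,\cO)$ in $\cC$, we define a symmetric monoidal
  $\infty$-category as the end
  \[ \mathcal{A}(\B,K,\cO):=\int_{b\in\B}\Alg_{\cO(b)}(\cC_K(b)). \]
  Evaluation at $b=1$ gives a symmetric monoidal forgetful functor to
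  $\cC$. This construction is contravariant in morphisms of families, and
  covariant in symmetric monoidal functors out of $\cC$.
\end{defn}

\begin{propn}\label{propn:free}
  Suppose $\cC$ is presentably symmetric monoidal. Then the forgetful
  functor $\mathcal{A}(\B,K,\cO)\to\cC$ is monadic and preserves sifted
  colimits. The monad is given, naturally in the family, by
  \[ x\mapsto\coprod_{r\geq 0}
    \bigl(K_!\cO(r)\otimes x^{\otimes r}\bigr)_{h\Sigma_r}. \]
\end{propn}
\begin{proof}
  Let $\cE\to\B$ be the simple monoidal fibration for
  $b\mapsto\Env(\cO(b))$, where $\Env$ is the symmetric monoidal envelope
  \cite[\S 2.2.4]{HA}. Its objects are $u(b)\otimes\xi^{\otimes s}$,
  where $\xi$ is the object of the operad, and
  \begin{equation}\label{eq:env}
    \Map_\cE\bigl(u(b')\otimes\xi^{\otimes r},u(b)\otimes\xi^{\otimes s}\bigr)
    \simeq\Map_\B(b',b)\times
    \coprod_{f\colon\mathbf{r}\to\mathbf{s}}\ \prod_{i\in\mathbf{s}}
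    \cO(b')(f^{-1}i).
  \end{equation}
  By the universal property of $\Env$ and the end formula for natural
  transformations \cite[Proposition 5.1]{GHN}, functors
  $[q]\to\mathcal{A}(\B,K,\cO)$ are the same as transformations
  $\Env(\cO(-))\to\Fun([q],\cC_K(-))$. Now
  $\Fun([q],\cC)_K(b)\to\Fun([q],\cC_K(b))$ is fully faithful, as both
  are full subcategories of the $K(b)$-comodules in $\Fun([q],\cC)$, and
  it is an equivalence for $b=1$. Since $\cE$ is simple, every such
  transformation factors through $\Fun([q],\cC)_K$. Applying
  Lemma~\ref{lem:adj} for all $q$, we get
  \begin{equation}\label{eq:corep}
    \mathcal{A}(\B,K,\cO)\simeq\Fun^{\otimes}_{\B/}(\cE,\cC)\simeq
    \Fun^{L,\otimes}_{\cP(\B)/}(\cP(\cE),\cC),
  \end{equation}
  where presheaves carry the Day convolution.

  The envelope of the trivial operad is the groupoid $\Feq$ of finite
  sets, so the forgetful functor is restriction along the essentially
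  surjective functor $j\colon\B\times\Feq\to\cE$. It is thus
  conservative. It also creates sifted colimits, since sifted colimits of
  symmetric monoidal functors to $\cC$ are computed pointwise.

  To find the left adjoint, consider the adjunction
  $j_!\colon\cP(\B\times\Feq)\rightleftarrows\cP(\cE):j^*$. Here $j_!$ is
  symmetric monoidal, so $j^*$ is lax symmetric monoidal. Viewing $\cO$ as
  a symmetric sequence in $\cP(\B)$, formula \eqref{eq:env} says that
  \[ j^*(u(b)\otimes\xi^{\otimes s})\simeq b\otimes\cO^{\otimes s}, \]
  with the lax structure maps given by concatenation. These maps are
  therefore equivalences on representables, and hence on all objects, as
  $j^*$ preserves colimits. The case $s=0$ shows that $j^*$ preserves the
  monoidal unit and that $\id\to j^*j_!$ is an equivalence on the image
  of $\cP(\B)$. So $j_!\dashv j^*$ is an adjunction of
  colimit-preserving symmetric monoidal functors under $\cP(\B)$.

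  It follows from \eqref{eq:corep} that precomposition with $j^*$ is left
  adjoint to the forgetful functor. The free algebra on $x$ thus has as
  underlying object the image of $j^*\xi\simeq\cO$ under the functor
  $\cP(\B\times\Feq)\to\cC$ determined by $K$ and $x$, which is the stated
  formula. Monadicity follows from \cite[Theorem 4.7.3.5]{HA}.
\end{proof}

Together with \cite[Corollary 4.7.3.16]{HA}, this gives:

\begin{cor}\label{cor:indep}
  A morphism of families that is an equivalence on realizations induces
  an equivalence on $\mathcal{A}$. \qed
\end{cor}

\begin{defn}
  For a Hopf $\infty$-operad $\cH$ in a presentably symmetric monoidal
  $\infty$-category $\cC$, we put
  \[ \Alg_\cH(\cC):=
    \mathcal{A}\bigl(\B',\mathrm{forget},\Map_{\X_\cC}(-,\cH)\bigr), \]
  where $\B'\subseteq\X_\cC$ is any small full subcategory that is closed
  under finite products and contains the $\cH(r)$. The presheaves
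  $\Map(-,\cH(r))$ on $\B'$ are representable, so this family has
  realization $\cH$. The choices of $\B'$ form a directed set, and so by
  Corollary~\ref{cor:indep} the result does not depend on $\B'$.
\end{defn}

Any family $(\B,K,\cO)$ with realization $\cH$ maps to this one once
$\B'$ is large enough: we lift $K_!$ to a product-preserving functor
$\cP(\B)\to\X_\cC$, and apply it to $\cO(b)\simeq\Map(b,\cO)$. This
morphism induces the identity on realizations. We therefore have a
symmetric monoidal equivalence
\begin{equation}\label{eq:any}
  \Alg_{K_!\cO}(\cC)\xrightarrow{\ \sim\ }\mathcal{A}(\B,K,\cO)
\end{equation}
over $\cC$, natural in the family. For $\B=*$ it shows that our notation
agrees with Lurie's when $\cH$ comes from $\Op$. It also shows that a
symmetric monoidal left adjoint $f\colon\cC\to\cC'$ induces a \emph{base
  change} functor $\Alg_\cH(\cC)\to\Alg_{f\cH}(\cC')$, which can be
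computed using any family that realizes $\cH$.

\begin{thm}\label{thm:tensor}
  Let $\cH$ be a Hopf $\infty$-operad in a presentably symmetric monoidal
  $\infty$-category $\cC$, and let $\cQ\in\Op$. There is a symmetric
  monoidal equivalence
  \[ \Alg_\cQ(\Alg_\cH(\cC))\simeq\Alg_{\cQ\boxtimes\cH}(\cC) \]
  over $\cC$, natural in $\cQ$ and $\cH$ and compatible with base change.
  It agrees with \eqref{eq:lurie} when $\cH$ comes from $\Op$.
\end{thm}
\begin{proof}
  Choose a family $(\B,K,\cO)$ that realizes $\cH$. The functor
  $\Alg_\cQ(-)$ preserves limits of symmetric monoidal
  $\infty$-categories, so \eqref{eq:any} and \eqref{eq:lurie} give
  \[ \Alg_\cQ(\Alg_\cH(\cC))\simeq
    \int_b\Alg_\cQ\bigl(\Alg_{\cO(b)}(\cC_K(b))\bigr)\simeq
    \mathcal{A}(\B,K,\cQ\otimes\cO). \]
  By Lemma~\ref{lem:BV}(iii) and \eqref{eq:any}, the right-hand side is
  $\Alg_{\cQ\boxtimes\cH}(\cC)$. Each step is natural in $\cQ$ and in the
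  family, and commutes with base change. Since every family realizing
  $\cH$ maps to the one that defines $\Alg_\cH(\cC)$, the equivalence does
  not depend on our choice. Taking $\B=*$ gives the last claim.
\end{proof}

It remains to compare our algebras with those of \cite{Hau}. The objects
$t_r$ form an operad in the ordinary category $\TT$, and its image under
$\cH$ is a $\cC$-enriched $\infty$-operad in the sense of \cite{CH},
which we call the \emph{underlying} enriched $\infty$-operad of $\cH$.

\begin{propn}\label{propn:compare}
  The $\infty$-category $\Alg_\cH(\cC)$ is equivalent over $\cC$ to the
  $\infty$-category of algebras for the underlying enriched
  $\infty$-operad of $\cH$, defined in \cite[\S 3]{Hau} as right modules
  in symmetric sequences that are concentrated in degree zero.
\end{propn}
\begin{proof}
  We use \eqref{eq:corep} for the tautological family. In this case $\cE$
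  is an ordinary category by \eqref{eq:env}, and $\xi$ is a classical
  algebra for the operad $(u(t_r))_r$: the action
  $u(t_r)\otimes\xi^{\otimes r}\to\xi$ is the generator of $F_{t_r}$. The
  representable presheaves and the empty presheaf span an ordinary
  symmetric monoidal subcategory of $\cP(\cE)$. Extending $\xi$ by
  $\emptyset$ in positive degrees therefore gives an algebra in
  $\cP(\cE)$ in the sense of \cite{Hau}. Pushing it forward along the
  functors in \eqref{eq:corep} defines the comparison functor.

  The target is monadic over $\cC$, and by \cite[\S 3]{Hau} its monad is
  given by the formula in Proposition~\ref{propn:free}. On the $r$th
  summand, the induced map of monads comes from the map
  $(t_r\otimes\mathbf{r})_{h\Sigma_r}\to j^*\xi$ in
  $\cP(\TT\times\Feq)$ adjoint to the action. This is the inclusion of
  the degree $r$ part of the symmetric sequence $j^*\xi$. The map of
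  monads is thus an equivalence, and \cite[Corollary 4.7.3.16]{HA}
  applies.
\end{proof}

\begin{remark}\label{rmk:strict}
  If $\cC$ is an ordinary category, then by the Yoneda lemma
  $\mathcal{A}(\TT,\cH,F)$ is the usual category of $\cH$-algebras with
  its usual tensor product. Suppose $\mathbf{H}$ is an admissible
  $\Sigma$-cofibrant Hopf operad in a combinatorial symmetric monoidal
  model category $\mathbf{V}$ with cofibrant unit. We then have a
  symmetric monoidal functor from the strict $\mathbf{H}$-algebras with
  cofibrant underlying object to $\Alg_{\mathbf{H}}(\mathbf{V}[W^{-1}])$.
  By \cite[Theorem 4.10]{Hau} and cofibrant replacement, this is the
  localization at the weak equivalences. In particular, for $\PP_n$,
  $\BD_0$ and $\BD_1$ in characteristic zero, our symmetric monoidal
  $\infty$-categories agree with those obtained from strict algebras, as
  in \cite{Saf,GH}.
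\end{remark}

\section{A Fourier Transform for Inner Product Spaces}\label{sec:fourier}

In this section we establish a universal property of
$\W:=\Fun(\J,\Sp)$, equipped with the pointwise smash product. We write
$\map$ for mapping spectra and omit $\Sigma^\infty$ from the notation.

\begin{defn}
  For $U\in\J$, let $\sigma_U\in\W$ be the functor
  $V\mapsto S^{U\otimes V}$. The homeomorphisms
  $S^{(U\oplus U')\otimes V}\cong S^{U\otimes V}\wedge S^{U'\otimes V}$
  make $U\mapsto\sigma_U$ a symmetric monoidal functor $\J\to\W$. The
  \emph{Fourier transform} is its extension to a symmetric monoidal left
  adjoint
  \[ \Phi\colon\Fun(\J^\op,\Sp)\to\W, \]
  where the source has the Day convolution for $\oplus$.
\end{defn}

\begin{thm}\label{thm:fourier}
  The functor $\Phi$ is an equivalence.
\end{thm}

\begin{notation}
  Put $y_U:=\J(-,U)_+$ and $h_V:=\J(V,-)_+$, so that
  $\Phi y_U\simeq\sigma_U$. Let $L:=\sigma_\R$ be the functor
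  $V\mapsto S^V$, and let $D\colon\W\to\W$ be the right adjoint of
  $L\otimes-$. Let $I=[0,\infty]\subseteq S^\R$, with base point $\infty$.
  For an inner product space $N$ with unit sphere $S(N)$, polar
  coordinates $(w,t)\mapsto tw$ give a homotopy pushout square of pointed
  spaces
  \begin{equation}\label{eq:polar}
    \begin{tikzcd}
      S(N)_+ \ar[r] \ar[d,"t=0"'] & S^0 \ar[d] \\
      S(N)_+\wedge I \ar[r] & S^N.
    \end{tikzcd}
  \end{equation}
\end{notation}

The proof uses this square twice, once in each variable of
$S^{U\otimes V}$. The next two lemmas are variants of computations in
\cite{Wei}.

\begin{lemma}\label{lem:D}
  A map $\alpha\colon L\otimes G\to X$ in $\W$ is adjoint to an
  equivalence $G\to DX$ if and only if for all $V$ the square
  \begin{equation}\label{eq:crit}
    \begin{tikzcd}
      S^V\wedge G(V) \ar[r,"\alpha"] \ar[d] & X(V) \ar[d] \\
      S^V\wedge I\wedge G(V) \ar[r] & X(V\oplus\R)
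    \end{tikzcd}
  \end{equation}
  is cartesian, where the bottom map is the restriction of $\alpha$ along
  $S^V\wedge I\wedge G(V)\to S^{V\oplus\R}\wedge G(V\oplus\R)$. In
  particular, there are natural fibre sequences
  \begin{equation}\label{eq:weiss}
    S^V\wedge DX(V)\to X(V)\to X(V\oplus\R),
  \end{equation}
  and $D$ preserves colimits.
\end{lemma}
\begin{proof}
  The restriction $\J(V\oplus\R,W)\to\J(V,W)$ is the sphere bundle of the
  vector bundle with fibre $f(V)^\perp$ at $f$. Apply \eqref{eq:polar}
  fibrewise to this bundle, and smash with $S^V\cong S^{f(V)}$. As $W$
  varies we get a pushout square
  \[
    \begin{tikzcd}
      S^V\wedge h_{V\oplus\R} \ar[r] \ar[d] & S^V\wedge h_V \ar[d] \\
      S^V\wedge I\wedge h_{V\oplus\R} \ar[r] & L\otimes h_V
    \end{tikzcd}
  \]
  in $\W$. The right map is $(v,f)\mapsto(f(v),f)$ and the bottom map is
  $(v,t,g)\mapsto(g(v,t),g|_V)$. Mapping into $X$ identifies
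  $DX(V)\simeq\map(L\otimes h_V,X)$ with the pullback of
  \[ \map(S^V,X(V))\to\map(S^V,X(V\oplus\R))\leftarrow
    \map(S^V\wedge I,X(V\oplus\R)). \]
  Evaluating at $f=\id$ and $g=\id$ shows that the map from $G(V)$ to this
  pullback is adjoint to \eqref{eq:crit}. As $I$ is contractible and $S^V$
  is invertible, this proves the criterion. Taking $\alpha$ to be the
  counit gives \eqref{eq:weiss}.
\end{proof}

\begin{lemma}\label{lem:shift}
  Let $s$ be the right adjoint of $y_\R\otimes-$, given by
  $sY=Y(\R\oplus-)$. Then the canonical transformation $\Phi s\to D\Phi$
  is an equivalence.
\end{lemma}
\begin{proof}
  Both functors are exact and preserve colimits, so it suffices to
  consider $y_U$. The map $\J(\R\oplus N,U)\to S(U)$ is a bundle with
  fibre $\J(N,w^\perp)$ at $w$. Hence
  $sy_U\simeq\colim_{w\in S(U)}y_{w^\perp}$, and the counit
  $y_\R\otimes sy_U\to y_U$ is induced by the isometries
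  $\R\oplus w^\perp\cong U$. It follows that $G:=\Phi sy_U$ takes $V$ to
  the Thom spectrum of the bundle $w^\perp\otimes V$ over $S(U)$, and that
  the map $\alpha\colon L\otimes G\to\sigma_U$ is given by
  \[ (v,w,z)\mapsto w\otimes v+z,\qquad
    v\in V,\ w\in S(U),\ z\in w^\perp\otimes V. \]
  The coordinates $(w,w\otimes v+z)$ identify $S^V\wedge G(V)$ with
  $S(U)_+\wedge S^{U\otimes V}$, and $\alpha$ with the projection. The
  bottom map of \eqref{eq:crit} takes $(v,t,w,z)$ to
  \[ (w\otimes v+z,\,tw)\in(U\otimes V)\oplus U=U\otimes(V\oplus\R). \]
  So \eqref{eq:crit} is the smash product of $S^{U\otimes V}$ with
  \eqref{eq:polar} for $N=U$, and Lemma~\ref{lem:D} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fourier}]
  Since $0$ is initial in $\J$ we have $\sigma_0\simeq h_0$. The map
  \[ Y(0)\simeq\map(y_0,Y)\to\map(\Phi y_0,\Phi Y)\simeq(\Phi Y)(0) \]
  is the identity of the sphere spectrum for $Y=y_U$. Both sides preserve
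  colimits in $Y$, so it is always an equivalence. By
  Lemma~\ref{lem:shift}, the map induced by $\Phi$ on
  $\map(y_{\R^q},Y)$ is then a composite of equivalences
  \[ \map(y_{\R^q},Y)\simeq\map(y_0,s^qY)\simeq\map(\sigma_0,\Phi s^qY)
    \simeq\map(\sigma_0,D^q\Phi Y)\simeq\map(\sigma_{\R^q},\Phi Y). \]
  The objects $y_{\R^q}$ generate the source, so $\Phi$ is fully faithful.

  It remains to show that the objects $\sigma_{\R^q}$ generate $\W$.
  Suppose that $\map(\sigma_{\R^q},X)\simeq D^qX(0)$ vanishes for all
  $q\geq 0$. If $D^qX(V)$ vanishes for all $q$, then so does
  $D^qX(V\oplus\R)$, by \eqref{eq:weiss} applied to $D^qX$. Induction on
  the dimension of $V$ gives $X\simeq 0$.
\end{proof}

Recall that a \emph{character} in $\cC$ is a symmetric monoidal functor
$\J\to\cC$. The pointwise tensor product of two characters is again a
character.

\begin{cor}\label{cor:ev}
  Let $\cC$ be a stable presentably symmetric monoidal $\infty$-category.
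  \begin{enumerate}[(i)]
  \item Restriction along $U\mapsto\sigma_U$ is an equivalence between
    symmetric monoidal left adjoints $\W\to\cC$ and characters in $\cC$. We
    write $\ev_\chi$ for the functor corresponding to $\chi$.
  \item For characters $\chi$ and $\psi$ there is a natural symmetric
    monoidal left adjoint
    $\ev_{\chi,\psi}\colon\Fun(\J\times\J,\Sp)\to\cC$ whose composites with
    $\pr_1^*$, $\pr_2^*$ and $\oplus^*$ are $\ev_\chi$, $\ev_\psi$ and
    $\ev_{\chi\otimes\psi}$, respectively.
  \end{enumerate}
\end{cor}
\begin{proof}
  Part (i) follows from Theorem~\ref{thm:fourier} and the universal
  property of Day convolution \cite[\S 4.8.1]{HA}. For (ii), the functors
  $\pr_1^*$ and $\pr_2^*$ exhibit $\Fun(\J\times\J,\Sp)\simeq\W\otimes\W$
  as a coproduct of stable presentably symmetric monoidal
  $\infty$-categories, so the first two conditions define
  $\ev_{\chi,\psi}$. The homeomorphisms
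  $S^{U\otimes(V\oplus W)}\cong S^{U\otimes V}\wedge S^{U\otimes W}$ give an
  equivalence of characters
  $\oplus^*\sigma_U\simeq\pr_1^*\sigma_U\otimes\pr_2^*\sigma_U$. The third
  condition now follows from (i).
\end{proof}

\begin{ex}\label{ex:evV}
  Evaluation at $V\in\J$ is a symmetric monoidal left adjoint
  $\W\to\Sp$. It corresponds to the character
  $\sigma^V\colon U\mapsto S^{U\otimes V}$, and we have
  $\sigma^V\otimes\sigma^W\simeq\sigma^{V\oplus W}$. We also write
  $\sigma^V$ for the composite with the unit $\Sp\to\cC$.
\end{ex}

\section{Additivity}\label{sec:add}

In this section we define the operads $\E_\chi$ and prove the additivity
theorems. We need a model for the little discs operads in which both
isometric embeddings and products are visible, and use a variant of
Steiner's operads \cite{Ste}.

\begin{defn}
  For $V\in\J$, let $\E_V(r)$ be the space of $r$-tuples of paths
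  $\gamma_i\colon[0,1]\to\Emb(V,V)$ of smooth embeddings such that
  $\gamma_i(1)=\id$ and the $\gamma_i(0)$ have pairwise disjoint images.
  Pointwise composition of paths makes this a topological operad. An
  isometric embedding $V\subseteq V'$ acts by
  $\gamma\mapsto\gamma\times\id_{V^\perp}$, continuously in the embedding,
  so we get a functor $\E_{(-)}\colon\J\to\Op$.
\end{defn}

\begin{propn}\label{propn:dunn}
  The operad $\E_{\R^n}$ is equivalent to the little $n$-cubes operad
  $\E_n$. There are equivalences $\E_V(r)\simeq\Conf_r(V)$ and
  $\E_V\otimes\E_W\simeq\E_{V\oplus W}$, natural in $V,W\in\J$, and the
  latter agrees with the Dunn--Lurie equivalence.
\end{propn}
\begin{proof}
  By definition $\E_V(r)$ is the homotopy fibre of
  $\Emb(\coprod_rV,V)\to\Emb(V,V)^r$. Taking values and derivatives at the
  origin identifies this map, up to homotopy equivalence, with the
  projection $\Conf_r(V)\times GL(V)^r\to GL(V)^r$. Hence the natural map
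  $(\gamma_i)\mapsto(\gamma_i(0)(0))$ to $\Conf_r(V)$ is an equivalence.

  The maps $\E_V(r)\times\E_W(s)\to\E_{V\oplus W}(rs)$ that take
  $((\gamma_i),(\delta_j))$ to $(\gamma_i\times\delta_j)$ define a
  bifunctor of operads. It is strictly natural in $V$ and $W$, and so gives
  a natural map $\E_V\otimes\E_W\to\E_{V\oplus W}$.

  To see that this is an equivalence, identify $\R$ with $(-1,1)$, and let
  $\E'_n\subseteq\E_{\R^n}$ consist of the paths of rectilinear
  embeddings. The rectilinear embeddings of the cube in itself form a
  convex set, so evaluating paths at $0$ is an equivalence from $\E'_n$ to
  the little cubes operad. The inclusion $\E'_n\to\E_{\R^n}$ is then also an
  equivalence, by comparison with $\Conf_r(\R^n)$. Both maps commute with
  the product bifunctors, so the claim is \cite[Theorem 5.1.2.2]{HA}.
\end{proof}

\begin{defn}
  Let $\E$ be the Hopf $\infty$-operad $V\mapsto\Sigma^\infty_+\E_V$ in
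  $\W$. For a character $\chi$ in a stable presentably symmetric monoidal
  $\infty$-category, we define
  \[ \E_\chi:=\ev_\chi(\E). \]
\end{defn}

By Corollary~\ref{cor:ev}(i) we have $f(\E_\chi)\simeq\E_{f\chi}$ for
every symmetric monoidal left adjoint $f$, and by Example~\ref{ex:evV} we
have $\E_{\sigma^V}\simeq\E_V$.

\begin{thm}\label{thm:add}
  For characters $\chi,\psi$ in a stable presentably symmetric monoidal
  $\infty$-category $\cC$, there is a natural equivalence of Hopf
  $\infty$-operads
  \[ \E_\chi\boxtimes\E_\psi\simeq\E_{\chi\otimes\psi}. \]
  For $V\in\J$ there is a natural symmetric monoidal equivalence
  \[ \Alg_{\E_V}(\Alg_{\E_\psi}(\cC))\simeq
    \Alg_{\E_{\sigma^V\otimes\psi}}(\cC) \]
  over $\cC$. Both are compatible with base change, and for
  $\psi=\sigma^W$ the second is the Dunn--Lurie equivalence.
\end{thm}
\begin{proof}
  By Proposition~\ref{propn:dunn} and Lemma~\ref{lem:BV}(ii), we have an
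  equivalence
  \[ \pr_1^*\E_{(-)}\boxtimes\pr_2^*\E_{(-)}\simeq\oplus^*\E_{(-)} \]
  of Hopf $\infty$-operads in $\Fun(\J\times\J,\cS)$. Apply the symmetric
  monoidal left adjoint $\ev_{\chi,\psi}\circ\Sigma^\infty_+$. It preserves
  $\boxtimes$ by Lemma~\ref{lem:BV}(i), and by Corollary~\ref{cor:ev}(ii) it
  takes the three operads to $\E_\chi$, $\E_\psi$ and
  $\E_{\chi\otimes\psi}$. This gives the first equivalence. The second
  follows by taking $\chi=\sigma^V$ and applying Theorem~\ref{thm:tensor}.

  Compatibility with a base change $f$ holds because
  $f\circ\ev_{\chi,\psi}\simeq\ev_{f\chi,f\psi}$. Finally,
  $\ev_{\sigma^V,\sigma^W}$ is evaluation at $(V,W)$, so the last claim
  follows from the last claims of Proposition~\ref{propn:dunn} and
  Theorem~\ref{thm:tensor}.
\end{proof}

We now specialize to the Beilinson--Drinfeld operads.

\begin{notation}
  Let $\Fil:=\Fun((\Z,\leq)^\op,\Sp)$ and $\Gr$ be the
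  $\infty$-categories of filtered and of graded spectra, with Day
  convolution. We write a filtered spectrum as
  $\cdots\to M^{\geq i+1}\to M^{\geq i}\to\cdots$ and call $i$ the
  \emph{weight}. Let $\mathbb{S}(i)$ be the object represented by $i$, and
  $\hbar\colon\mathbb{S}(0)\to\mathbb{S}(1)$ the canonical map. The colimit
  $|{-}|\colon\Fil\to\Sp$ and the associated graded $\gr\colon\Fil\to\Gr$
  are symmetric monoidal left adjoints. They take $\hbar$ to the identity
  and to zero, respectively.
\end{notation}

\begin{defn}
  Let $\beta$ be the character in $\Fil$ obtained by composing
  $\dim\colon\J\to(\Z,\leq)$ with $i\mapsto\mathbb{S}(i)$. For $V\in\J$ we
  define
  \[ \BD_V:=\E_{\sigma^V\otimes\beta},\qquad\PP_V:=\gr\BD_V, \]
  and we write $\BD_n$ and $\PP_n$ when $V=\R^n$.
\end{defn}

The character $|\beta|$ is constant at the unit, so that
$|\BD_V|\simeq\Sigma^\infty_+\E_V$. Thus $\BD_V$ is an $O(V)$-equivariant
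filtration of the stable little discs operad.

\begin{thm}\label{thm:BD}
  There are $O(V)\times O(W)$-equivariant equivalences of Hopf
  $\infty$-operads
  \[ \E_V\boxtimes\BD_W\simeq\BD_{V\oplus W},\qquad
    \E_V\boxtimes\PP_W\simeq\PP_{V\oplus W}, \]
  where the second is the associated graded of the first. For every
  presentably symmetric monoidal $\infty$-category $\cC$ with a symmetric
  monoidal left adjoint $\Fil\to\cC$, there is an
  $O(V)\times O(W)$-equivariant symmetric monoidal equivalence
  \[ \Alg_{\E_V}(\Alg_{\BD_W}(\cC))\simeq\Alg_{\BD_{V\oplus W}}(\cC) \]
  over $\cC$, compatible with base change. If $\Fil\to\cC$ factors through
  $|{-}|$, it is the Dunn--Lurie equivalence.
\end{thm}
\begin{proof}
  Apply Theorem~\ref{thm:add} to $\chi=\sigma^V$ and
  $\psi=\sigma^W\otimes\beta$, and to their images in $\Gr$ and in $\cC$.
  Equivariance follows from naturality in $\chi$ and $\psi$.
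\end{proof}

\begin{remark}
  The character $\beta\otimes\beta$ is obtained from $\beta$ by doubling
  weights. So Theorem~\ref{thm:add} also shows that $\BD_m\boxtimes\BD_n$ is
  $\BD_{m+n}$ with $\hbar$ replaced by $\hbar^2$, and that
  $\PP_m\boxtimes\PP_n\simeq\PP_{m+n}$ once we forget the weights.
\end{remark}

\section{Comparison with the Classical Operads}\label{sec:classical}

To deduce the conjecture from Theorem~\ref{thm:BD}, we must check that
our operads are the usual ones. Let $R$ be a commutative ring, and write
$\Fil(R)$ and $\Gr(R)$ for filtered and graded objects in the derived
$\infty$-category $\cD(R)$. The Rees construction identifies $\Fil(R)$
with graded $R[\hbar]$-modules. Degrees are homological.

\begin{defn}\label{defn:classical}
  For $n\in\Z$, the \emph{classical Poisson operad} $\mathbf{P}_n$ is
  generated by a unit and a commutative associative product $\mu$ in
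  weight $0$, and a Lie bracket $\lambda$ of degree $n-1$ and weight $1$
  that is a derivation in each variable. It is a Hopf operad with
  $\Delta\mu=\mu\otimes\mu$ and
  $\Delta\lambda=\lambda\otimes\mu+\mu\otimes\lambda$. The \emph{classical
    Beilinson--Drinfeld operads} \cite{CG,CPTVV,MS} are the following
  filtered Hopf operads:
  \begin{itemize}
  \item $\mathbf{BD}_0$ is $\mathbf{P}_0$ with the differential
    $d\mu=\lambda$, filtered by weight;
  \item $\mathbf{BD}_1$ is the associative operad, with weight $\geq i$
    spanned by the composites that involve at least $i$ commutators;
  \item for $n\geq 2$, $\mathbf{BD}_n$ is $C_*(\E_n;R)$ with the Postnikov
    filtration $\tau_{\geq i(n-1)}$.
  \end{itemize}
  For $n\geq 2$ the Hopf operad $H_*(\E_n;R)$ is $\mathbf{P}_n$, by Cohen's
  computation \cite{Coh}.
\end{defn}

The comparison only needs the following rough description of $\E$.

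\begin{lemma}\label{lem:cells}
  Each $\E(r)\in\W$ is a finite iterated extension of objects
  $\Sigma^{-i}\sigma_{\R^i}$ with $i\geq 0$.
\end{lemma}
\begin{proof}
  Let $Y=\Conf_r(V)\times V$, and let $Y_j\subseteq Y$ be the open subset
  where the last point differs from the $j$th, so that
  $\Conf_{r+1}(V)=\bigcap_jY_j$. On suspension spectra of homotopy
  cofibres we have a map
  \[ Y/\Conf_{r+1}(V)\to\bigoplus_{j=1}^rY/Y_j, \]
  natural in $V$. All these spaces are bundles over $\Conf_r(V)$, and the
  map is an equivalence on fibres by excision, so it is an equivalence.
  Translation by the $j$th point gives natural equivalences
  $Y/Y_j\simeq\Conf_r(V)_+\wedge V/(V\setminus 0)\simeq
  \Conf_r(V)_+\wedge S^V$. We thus have fibre sequences
  \[ \E(r+1)\to\E(r)\to(\E(r)\otimes\sigma_\R)^{\oplus r} \]
  in $\W$, and the claim follows by induction from $\E(0)\simeq\sigma_0$.
\end{proof}

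\begin{thm}\label{thm:classical}
  For every commutative ring $R$ and $n\geq 0$, there are equivalences of
  Hopf $\infty$-operads $R\otimes\PP_n\simeq\mathbf{P}_n$ in $\Gr(R)$ and
  $R\otimes\BD_n\simeq\mathbf{BD}_n$ in $\Fil(R)$.
\end{thm}
\begin{proof}
  Let $\mathcal{F}_n\subseteq\Fil(R)$ be the full subcategory of finite
  iterated extensions of the objects $c_i:=R(i)[i(n-1)]$ with $i\geq 0$. It
  is closed under tensor products, and $R\otimes\BD_n$ takes values in it
  by Lemma~\ref{lem:cells}. We have
  \begin{equation}\label{eq:cells}
    \map(c_i,c_j)\simeq
    \begin{cases} R[(j-i)(n-1)], & i\leq j,\\ 0, & i>j. \end{cases}
  \end{equation}
  The functor $\gr$ takes $\mathcal{F}_n$ to the full subcategory
  $\mathcal{G}_n\subseteq\Gr(R)$ of finite sums of the $\gr c_i$. This is
  an ordinary symmetric monoidal category, on which homology is fully
  faithful.

  \emph{The case $n\geq 2$.} By \eqref{eq:cells}, the cofibre of
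  $\map(M,N)\to\map(|M|,|N|)$ is concentrated in negative degrees when
  $M=c_i$ and $N=c_j$, and hence for all $M,N\in\mathcal{F}_n$. So $|{-}|$
  is fully faithful on $\mathcal{F}_n$. Both $R\otimes\BD_n$ and
  $\mathbf{BD}_n$ are lifts of $C_*(\E_n;R)$ to $\mathcal{F}_n$, and so they
  are equivalent. The associated graded is then
  $H_*(\E_n;R)\cong\mathbf{P}_n$.

  \emph{The Poisson operads for $n=0,1$.} Let $\mathrm{sh}$ be the
  symmetric monoidal autoequivalence of $\Gr(R)$ that shifts weight $i$ by
  $2i$, defined strictly on graded chain complexes. The operad
  $R\otimes\PP_n$ is $\E_{\pi_n}$, where $\pi_n$ is the character that takes
  $U$ to $R\otimes S^{U\otimes\R^n}$ in weight $\dim U$. The characters
  $\pi_{n+2}$ and $\mathrm{sh}\circ\pi_n$ both take values in the ordinary
  category $\mathcal{G}_{n+3}$, and both take non-invertible morphisms to
  zero. The complex orientation of $U\otimes\R^2$ is invariant under
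  isometries and compatible with direct sums, so it gives an isomorphism
  between these characters. Therefore
  $R\otimes\PP_{n+2}\simeq\mathrm{sh}(R\otimes\PP_n)$. Since also
  $\mathbf{P}_{n+2}\cong\mathrm{sh}(\mathbf{P}_n)$, the claim follows from
  the previous case.

  \emph{The operad $\BD_1$.} By \eqref{eq:cells}, all extensions in
  $\mathcal{F}_1$ split, and $\mathcal{F}_1$ is a full subcategory of the
  ordinary category of filtered $R$-modules. So $R\otimes\BD_1$ is an
  aritywise finite filtration of the associative Hopf operad $H_0(\E_1;R)$,
  with associated graded $\mathbf{P}_1$. In arity $2$ the counit
  $R[\Sigma_2]\to R$ is a filtered map. It induces a surjection from the
  rank one module $\gr^0$ to $R$, which must be an isomorphism. The part of
  weight $\geq 1$ is thus the kernel of the counit, which is spanned by the
  commutator. It follows that our filtration contains the commutator
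  filtration. Since $\mathbf{P}_1$ is generated in arities $0$ and $2$, the
  $i$th term of the commutator filtration maps onto $\gr^i$. The two
  filtrations therefore agree, by descending induction on $i$.

  \emph{The operad $\BD_0$.} Consider bounded complexes of finitely
  generated free $R$-modules in degrees $\leq 0$, and filter each by its
  subcomplexes in degrees $\leq -i$. This gives a symmetric monoidal
  functor from the ordinary category of such complexes to $\mathcal{F}_0$.
  It is an equivalence by the description of the heart of the Beilinson
  $t$-structure \cite[Theorem 5.4]{BMS}. So $R\otimes\BD_0$ is a strict dg
  Hopf operad whose underlying graded Hopf operad is $\mathbf{P}_0$. Its
  differential is determined by its values on the generators. For degree
  reasons it vanishes on the unit and on $\lambda$, and $d\mu=c\lambda$ for
  some $c\in R$. The complex in arity $2$ is acyclic because $\E_0(2)$ is
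  empty, so $c$ is a unit. Rescaling $\lambda$ is an automorphism of the Hopf
  operad $\mathbf{P}_0$, so we may take $c=1$.
\end{proof}

Theorems~\ref{thm:BD} and \ref{thm:classical} prove the BD additivity
conjecture: we can take $\cC$ to be graded or ungraded modules over
$R[\hbar]$, or complete modules over $R[[\hbar]]$. From now on we do not
distinguish our operads from the classical ones. At $\hbar=0$ we get:

\begin{cor}\label{cor:poisson}
  Let $R$ be a commutative ring, $m\geq 0$ and $n\in\Z$. Then
  $\E_m\boxtimes\PP_n\simeq\PP_{m+n}$ as Hopf $\infty$-operads in $\Gr(R)$.
  Hence there is a symmetric monoidal equivalence
  \[ \Alg_{\E_m}(\Alg_{\PP_n}(\cC))\simeq\Alg_{\PP_{m+n}}(\cC) \]
  for every $R$-linear presentably symmetric monoidal $\infty$-category
  $\cC$.
\end{cor}
\begin{proof}
  For $n\geq 0$ the first equivalence follows from Theorems~\ref{thm:BD} and
  \ref{thm:classical}. For $n<0$, apply a negative power of $\mathrm{sh}$ and
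  use Lemma~\ref{lem:BV}(i). Then apply Theorem~\ref{thm:tensor}.
\end{proof}

We end the section with a uniqueness result, which lets us compare this
equivalence with Safronov's. Let $k$ be a field of characteristic zero, and
for $c\in k^\times$ let $\rho_c$ denote the functor on $\PP_n$-algebras that
multiplies the bracket by $c$.

\begin{propn}\label{propn:unique}
  Let $\Psi\colon\Alg_{\PP_{n+1}}(\cD(k))\to\Alg_{\E_1}(\Alg_{\PP_n}(\cD(k)))$
  be an equivalence over $\cD(k)$. If $n\neq 0$, assume also that
  $\Psi\rho_2\simeq\rho_2\Psi$. Then for some $c\in k^\times$ the functor
  $\Psi\rho_c$ is equivalent to that of Corollary~\ref{cor:poisson}.
\end{propn}
\begin{proof}
  For a symmetric sequence $M$ in $\cD(k)$, let $T_M$ be the endofunctor
  $x\mapsto\bigoplus_r(M(r)\otimes x^{\otimes r})_{h\Sigma_r}$. We first
  show that
  \begin{equation}\label{eq:nat}
    \map(x^{\otimes r},T_M)\simeq\map_{k_r}(k,M(r)),
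  \end{equation}
  where $k_r$ is the tensor product over $\mathbb{Q}$ of $r+1$ copies of
  $k$. By adjunction, the left-hand side is the spectrum of transformations
  from $G=x_1\otimes\cdots\otimes x_r$ to $T_M(x_1\oplus\cdots\oplus x_r)$.
  The target is the sum of $M(r)\otimes G$ and finitely many functors $H$,
  each of which is, in some variable $x_i$, either constant or a sum of
  terms homogeneous of degrees $d\geq 2$. In the first case $\map(G,H)=0$,
  since $G$ vanishes at $x_i=0$. In the second case the assembly map
  $\Sigma H(x_i)\to H(\Sigma x_i)$ is null, because the diagonals
  $S^1\to S^d$ are rationally $\Sigma_d$-equivariantly null. The assembly map
  of $G$ is an equivalence, so again $\map(G,H)=0$. Finally, functors
  $\cD(k)^r\to\cD(k)$ that preserve colimits in each variable are equivalent
  to $k_r$-modules, which gives \eqref{eq:nat}.

  Call a weight-graded symmetric sequence \emph{pure} if its part of weight
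  $i$ is concentrated in degree $in$. The pure sequences form an ordinary
  monoidal category under the composition product. We map it to the monoidal
  $\infty$-category of endofunctors with a $\Z$-action, by letting the
  generator act on $T_M$ by $2^i$ in weight $i$. This monoidal functor is
  fully faithful. Indeed, by passing to sums and retracts we may assume that
  the source is free on one generator of arity $r$ and weight $i$. By
  \eqref{eq:nat} the other weights of $M(r)$ do not contribute to the
  homotopy fixed points, and the mapping space that remains is the discrete
  space of elements of $M(r)$ of weight $i$. For $n=0$, \eqref{eq:nat} shows
  that $M\mapsto T_M$ is already fully faithful on ungraded sequences in
  degree $0$, without any action.

  Let $\alpha$ be the composite of $\Psi$ with the inverse of our
  equivalence. It is an autoequivalence over $\cD(k)$, and so corresponds to
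  an automorphism of the monad $T=T_{\PP_{n+1}}$. Suppose $n\neq 0$. Our
  equivalence comes from one of graded operads, so it commutes with $\rho_2$,
  and hence $\alpha\rho_2\simeq\rho_2\alpha$ as functors. By \eqref{eq:nat},
  the endomorphisms of the forgetful functor form the discrete space
  $\Map(\id,T)\simeq k$. The two corresponding automorphisms of $T$ thus
  differ by conjugation with a scalar. This scalar is $1$, since $\rho_2$
  acts trivially on $T(0)=k$. So $\alpha$ lifts to a $\Z$-equivariant
  automorphism of $T$.

  In all cases, full faithfulness now shows that $\alpha$ comes from a strict
  automorphism of $\PP_{n+1}$. This multiplies $\mu$ and $\lambda$ by
  scalars, by the weights if $n\neq 0$ and by the $\Sigma_2$-action if $n=0$.
  Conjugation by a scalar multiplies both by the same factor, and induces a
  functor equivalent to the identity. Hence $\alpha$ is equivalent to a
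  rescaling of the bracket.
\end{proof}

\begin{remark}\label{rmk:safronov}
  Safronov's equivalence commutes with the forgetful functors by the main
  theorem of \cite{Saf}, so for $n=0$ the proposition applies to it directly.
  For other $n$, the extra hypothesis can be read off from his construction.
  This takes a $\PP_{n+1}$-algebra $A$ to its Harrison complex
  $\mathfrak{g}$, a curved shifted Lie bialgebra, then to $U(\mathfrak{g})$,
  and then to the cobar construction. Doubling the bracket of $A$ doubles
  that of $\mathfrak{g}$. Multiplication by $2$ on $\mathfrak{g}$ turns this
  into doubling the cobracket and halving the curvature. On the cobar
  construction this halves the product and doubles the unit, which up to
  conjugation by a scalar is the same as doubling the bracket. We have not
  computed the constant $c$; it depends on how the generators are normalized.
\end{remark}

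\section{Formality and Factorization Algebras}\label{sec:appl}

In this section we record two consequences of BD additivity. Let $k$ be a
field of characteristic zero and $n\geq 2$. By a \emph{formality
  equivalence} for $\E_n$ we mean an equivalence of Hopf $\infty$-operads
$C_*(\E_n;k)\simeq\PP_n$ that is the identity on homology. For $n=2$ every
Drinfeld associator gives one \cite{Tam,Fre}.

\begin{cor}
  A formality equivalence for $\E_n$ determines one for $\E_{m+n}$ for every
  $m\geq 0$, such that the square of symmetric monoidal equivalences
  \[
    \begin{tikzcd}[column sep=large]
      \Alg_{\E_{m+n}}(\cC) \ar[r,"\text{Dunn--Lurie}"] \ar[d] &
      \Alg_{\E_m}(\Alg_{\E_n}(\cC)) \ar[d] \\
      \Alg_{\PP_{m+n}}(\cC) \ar[r,"\text{Poisson}"] &
      \Alg_{\E_m}(\Alg_{\PP_n}(\cC))
    \end{tikzcd}
  \]
  commutes for every $k$-linear presentably symmetric monoidal
  $\infty$-category $\cC$.
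\end{cor}
\begin{proof}
  Write $M\mapsto M[\hbar]$ for the symmetric monoidal left adjoint
  $\Gr(k)\to\Fil(k)$ given by the split filtration. As $|{-}|$ is fully
  faithful on $\mathcal{F}_n$, a formality equivalence is the same as an
  equivalence $\phi\colon\BD_n\simeq\PP_n[\hbar]$ whose associated graded is
  the identity. By Theorem~\ref{thm:BD} and Lemma~\ref{lem:BV}(i), we get
  \[ \BD_{m+n}\simeq\E_m\boxtimes\BD_n\xrightarrow{\E_m\boxtimes\phi}
    \E_m\boxtimes(\PP_n[\hbar])\simeq(\E_m\boxtimes\PP_n)[\hbar]\simeq
    \PP_{m+n}[\hbar]. \]
  The associated graded of this composite is the identity, since Poisson
  additivity is the associated graded of BD additivity. Setting $\hbar=1$
  gives the formality equivalence for $\E_{m+n}$. The square commutes by the
  naturality of Theorem~\ref{thm:tensor} in $\cH$.
\end{proof}

Next, let $M$ be a smooth $n$-manifold, with a chosen Riemannian metric. A
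\emph{locally constant factorization algebra} on $M$ in a symmetric monoidal
$\infty$-category $\cD$ is an algebra for the operad of disjoint open discs
in $M$ that takes each inclusion of one disc in another to an equivalence.
By \cite[Theorem 5.4.5.9 and Remark 5.4.5.2]{HA}, these form the
$\infty$-category
\[ \mathrm{Fact}^{\mathrm{lc}}_M(\cD)\simeq\lim_{x\in M}\Alg_{\E_{T_xM}}(\cD), \]
where the limit is over the homotopy type of $M$. Taking $W=0$ in
Theorem~\ref{thm:BD} and using its $O(n)$-equivariance, we get:

\begin{cor}
  For $\cC$ as in Theorem~\ref{thm:BD}, there is a symmetric monoidal
  equivalence
  \[ \mathrm{Fact}^{\mathrm{lc}}_M(\Alg_{\BD_0}(\cC))\simeq
    \lim_{x\in M}\Alg_{\BD_{T_xM}}(\cC), \]
  compatible with setting $\hbar=0$. In particular, the space of
  $\BD_n$-quantizations of a $\PP_n$-algebra is equivalent to the space of
  locally constant $\BD_0$-quantizations of the corresponding
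  $\PP_0$-factorization algebra on $\R^n$. \qed
\end{cor}

\end{document}
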